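\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\unit}{(\text{unit})}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title[Rational curves on K3 surfaces]{Rational curves on K3 surfaces of arbitrary genus and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
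\keywords{Rational curves, K3 surfaces, Monodromy groups, Positive characteristic}
\subjclass[2020]{Primary 14J28; Secondary 14G17, 14N10, 20B25}

\begin{document}

\begin{abstract}
The generic primitively polarized $K3$ surface $(S,L)$ of genus $g\ge2$, over an algebraically closed field of characteristic $p\ge0$, has $n_g$ rational curves in $|L|$, where $n_g$ is the Yau--Zaslow number. We determine the monodromy group of these curves for all $g$ and all $p$. It is the full symmetric group, except when $p=2$ and $n_{g-1}+n_{g-4}+n_{g-9}+\cdots$ is even, in which case it is the alternating group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p\ge0$, and $g\ge2$. A \emph{rational curve} is an integral curve of geometric genus zero.

Let $\mathfrak B_g$ be the moduli stack over $k$ of $K3$ surfaces $S$ with a primitive ample class $L$ of square $2g-2$. It is irreducible; for arbitrary $p$ and $g$ this is due to Madapusi \cite[Theorem A]{Mad}. Over $\CC$, the rational curves in $|L|$ on the generic surface are nodal \cite{Ch3}, and by \cite{YZ,Be} their number is the coefficient $n_g$ in
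$$\sum_{g\ge0}n_gq^g=\prod_{n\ge1}(1-q^n)^{-24}=1+24q+324q^2+3200q^3+25650q^4+\cdots.$$
We will see along the way that both statements hold for every $p$. The rational curves thus define a cover of degree $n_g$ of a dense open part of $\mathfrak B_g$. We write $\Gamma_g\subseteq S_{n_g}$ for its monodromy group.

Over $\CC$, Chen \cite{Ch1} conjectured that $\Gamma_g$ is transitive, and Ciliberto and Dedieu \cite{CD1} proved this for $3\le g\le11$, $g\ne10$. The question whether $\Gamma_g=S_{n_g}$ was raised in \cite{CD2}; see \cite[Question 1.4]{Zh}. It was answered positively for $g=2$ by Harris's theorem on bitangents \cite{Ha}, for $g=3$ by Zhan \cite{Zh} and Saini \cite{Sa}, and for $g=4$ by Saini \cite{Sa}. The related irreducibility theorem of Bruno and Lelli-Chiesa \cite{BLC} concerns curves of geometric genus at least $4$.

A result over $\CC$ passes to characteristic $p$ only outside an unspecified finite set of primes depending on $g$. We determine $\Gamma_g$ in every genus and every characteristic, and find that there is exactly one exceptional prime.

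\begin{theorem}[Main Theorem]\label{main}
Let $g\ge2$, and put $\epsilon_g=\sum_{1\le j\le\sqrt g}(-1)^{j-1}n_{g-j^2}$. Then
$$\Gamma_g=\begin{cases}A_{n_g}&\text{if $p=2$ and $\epsilon_g$ is even,}\\ S_{n_g}&\text{otherwise.}\end{cases}$$
\end{theorem}

For example, in characteristic $2$ we have $\Gamma_2=A_{324}$, $\Gamma_3=A_{3200}$ and $\Gamma_4=S_{25650}$. So of the two cases treated in \cite{Sa}, one persists in every characteristic and the other does not. Since $n_j$ is even unless $8\mid j$, the number $\epsilon_g$ is even unless $g\equiv0,1,4\pmod 8$. The theorem concerns $|L|$ only, and we claim nothing about multiples of $L$.

Like \cite{Ha,Zh,Sa}, we first prove multiple transitivity and then look for an odd permutation. In place of projective models we use a degeneration to a union of two rational surfaces, a variant of the one in \cite{CLM}. The limits of rational curves consist mostly of chains of rulings. These chains were introduced by Chen \cite{Ch1,Ch2}, and the two kinds that occur here are his types II and III. The partitions which encode the first kind recall those of Bryan and Leung \cite{BL}. Our main step describes, uniformly in $p$, what happens when chains of the two kinds collide. In characteristic $2$ we also refine Beauville's argument \cite{Be} from Euler characteristics to determinants; for a quadratic refinement of that argument see \cite{PP}. Only the case $p=2$ uses the classification of finite simple groups.

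Section 2 defines the cover and outlines the argument. Section 3 studies the degeneration and proves that $\Gamma_g$ is $16$-transitive. Sections 4 and 5 finish the proof for $p\ne2$ and for $p=2$.

\section{Outline of the proof}

\subsection{The cover}
In the moduli stack over $\ZZ$, let $\mathcal U$ be the locus where the stack is smooth over $\ZZ$, every member of $|L|$ is integral, and every rational member is nodal. This locus is open. Indeed, once all members are integral, the stable maps of genus zero with image in $|L|$ are the normalizations of the rational curves, so these curves form a proper family.

\begin{lemma}\label{cover}
The rational curves, and the branches at their nodes, form finite \'etale covers of $\mathcal U$ of degrees $n_g$ and $2gn_g$.
\end{lemma}
\begin{proof}
If $C\in|L|$ is rational and nodal, then $L|_C=\omega_C$, and no nonzero section of $\omega_C$ vanishes at all $g$ nodes. So the smoothing parameters of the nodes are relative local coordinates on $|L|$ at $C$. This gives \'etaleness. The degree is $n_g$ in characteristic $0$ by \cite{Be}, hence everywhere, since $\mathcal U$ is flat over $\ZZ$.
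\end{proof}

We will show that $\mathcal U_k$ is nonempty. Then $\Gamma_g$ is the monodromy group of the first cover over $\mathcal U_k$. For any field $K\supseteq k$ and any $K$-point of $\mathcal U_k$, the Galois group of $K$ acts on the rational curves through a subgroup of $\Gamma_g$. Enlarging $k$ does not change $\Gamma_g$, so we assume that $k$ is uncountable.

\subsection{Multiple transitivity}
Our degeneration depends on sixteen points $c_i$ of an elliptic curve $E$. The limit of a rational curve is described by one partition for each $c_i$, together with weights at certain special points of $E$. Moving $c_i$ onto a special point trades boxes of the $i$-th partition against weights. By such moves any sixteen curves can be brought simultaneously into standard positions, each of which is the limit of only one curve.

\subsection{A simple transposition}
For $p\ne2$ we find a collision in which only three curves interact. They are the roots of an explicit cubic, whose discriminant has a factor of odd multiplicity along which all the other curves remain immersed.

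\subsection{The sign in characteristic 2}
Let $\chi$ be the sign character of the monodromy on the curves, $\beta$ the sign on the branches, and $\delta$ the determinant on $H^2(S)$. We prove $\chi\beta=\delta^{\epsilon_g}$ over $\CC$, and this identity specializes to characteristic $2$. There $\delta$ is nontrivial, while the residue theorem shows that $\beta$ is trivial.

\section{Preliminaries}

\subsection{A degenerate K3 surface}
Let $E$ be an elliptic curve over $k$, and let $\eta,\eta'\in E(k)$ be linearly independent over $\ZZ$. The effective divisors of degree two with a given sum form a pencil. Embed $E$ in $Q_1=\PP^1\times\PP^1$ by the pencils with sums $0$ and $g\eta$, and in $Q_2=\PP^1\times\PP^1$ by those with sums $\eta$ and $\eta'$. Put $X_0=Q_1\cup_EQ_2$. Its dualizing sheaf is trivial, and $T^1=N_{E/Q_1}\otimes N_{E/Q_2}$ has degree $16$. A \emph{ruling} will always be a fibre of the first projection. Thus the rulings of $Q_1$ join $e\in E$ to $-e$, and those of $Q_2$ join $e$ to $\eta-e$.

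The bundles $\OO(g-1,1)$ on $Q_1$ and $\OO(g,0)$ on $Q_2$ glue to a line bundle $L$ on $X_0$. Since $\OO(g-3,-1)$ has no cohomology, $H^i(X_0,L)=H^i(Q_2,\OO(g,0))$ for all $i$. So a nonzero section $\rho$ of $L$ is determined, up to a scalar, by the $g$ rulings of $Q_2$ on which it vanishes. Its zero curve consists of rulings and of one reduced curve $\sigma\subset Q_1$, which is a section of the first projection. Taking orders of vanishing on $E$, put
$$d(e)=\ord_e\rho-\ord_{-e}\rho=\ord_e\rho-\ord_{e+\eta}\rho .$$
The function $d$ is odd, has finite support, and sums to zero on every coset of $\ZZ\eta$. It determines $\rho$ up to a scalar.

Let $\Lambda_0\supseteq k$ be a field or the coordinate ring of a smooth affine curve. Let $s\in H^0(T^1)\otimes\Lambda_0$, and assume that at every geometric point $s$ has sixteen zeros $c_1,\dots,c_{16}$ lying on distinct rulings of $Q_2$. Put $\Lambda=\Lambda_0[[\tau]]$.

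\begin{lemma}\label{family}
There is a formal deformation $(\mathfrak X,L)$ of $(X_0,L)$ over $\Lambda$, trivial modulo $\tau$, whose first-order class in $H^0(T^1)\otimes\Lambda_0$ is $s$. Its blow-up along $Q_2$ is the completion of a projective $\Lambda$-scheme $\mathcal X$, whose fibres over $\tau\ne0$ are $K3$ surfaces. The generic fibre, with its line bundle, has unobstructed deformations.
\end{lemma}
\begin{proof}
Let $0\to\Omega_{X_0}\to\mathcal P\to\OO\to0$ be the Atiyah extension of $L$. Deformations of $(X_0,L)$ have tangent space $\operatorname{Ext}^1(\mathcal P,\OO)$ and obstructions in $\operatorname{Ext}^2(\mathcal P,\OO)=H^0(\mathcal P)^*$. The cokernel of $\operatorname{Ext}^1(\mathcal P,\OO)\to H^0(T^1)$ embeds in $H^2(\mathcal P^\vee)=H^0(\mathcal P^{\vee\vee})^*$. The local equation $xy=0$ shows, as in \cite{Fr}, that the torsion of $\Omega_{X_0}$ is $(T^1)^{-1}$, and that the quotient by it is reflexive and embeds in $\Omega_{Q_1}\oplus\Omega_{Q_2}$. These sheaves have no sections. Moreover the extension does not split on a ruling of $Q_1$, where $L$ has degree one. Hence $H^0(\mathcal P)=H^0(\mathcal P^{\vee\vee})=0$. We obtain a deformation over the completion of $H^0(T^1)$ at $0$, and pull it back along $\tau s$.

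Along $E$ the local equation of $\mathfrak X$ is $xy=\tau$, except at the $c_i$, where it is $xy=\tau w$. The blow-up is a small resolution. Its special fibre is $Q_1\cup\widetilde Q_2$, where $\widetilde Q_2$ is the blow-up of $Q_2$ at the $c_i$. The bundle $L^n(-\widetilde Q_2)$ is ample for large $n$, because $E$ is positive on every component of every fibre of $\widetilde Q_2\to\PP^1$. So the blow-up is algebraizable. The fibres over $\tau\ne0$ are smooth, with trivial canonical bundle and $H^1(\OO)=0$. Finally, $H^0(\mathcal P)=0$ on the generic fibre by semicontinuity on $\mathfrak X$.
\end{proof}

The blow-up serves mainly to algebraize. Limits of curves will be described by their images in $X_0$.

\subsection{Chains of rulings}
For $e\in E$ and $j\in\ZZ$ put $e_{2j}=e-j\eta$ and $e_{2j-1}=j\eta-e$. The points $e_j$ and $e_{j-1}$ are joined by a ruling, which lies in $Q_1$ for even $j$ and in $Q_2$ for odd $j$. The union of these rulings is the \emph{chain} of $e$. Distinct chains are disjoint.

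\begin{definition}
A point $z\in E$ is \emph{special of level $h\in\ZZ$} if $2z=h\eta$. A geometric point of $\Spec\Lambda_0$ is \emph{good} if no chain contains two of the $c_i$.
\end{definition}

If $z$ is not special, the $z_j$ are distinct. If $z$ has level $h$, then $z_j=z_{2h-1-j}$, the points $z_j$ with $j<h$ are distinct, and the chain ends with a ruling tangent to $E$ at $z_{h-1}=z_h$.

From now on $(R,\fm)$ is a complete noetherian local domain over $\Lambda$, with algebraically closed residue field $\kappa$ and $0\ne\tau\in\fm$, whose closed point is good. Let $z\in E(\kappa)$, and let $l,l'\ge1$ be such that the points $z_j$, $-l'\le j<l$, are distinct. Let $Z$ be the union of the rulings joining these points, and $\mathfrak N$ the completion of $\mathfrak X_R$ along $Z$. Modulo $\tau$, the formal scheme $\mathfrak N$ is the product of a formal disc with a chain of projective lines, to each end of which a formal branch is attached. We call the resulting pieces at $z_{l-1}$ and $z_{-l'}$ the \emph{upper} and \emph{lower sheets}.

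In particular $H^1(\OO)$ vanishes on the closed fibre of $\mathfrak N$. So functions lift, and a line bundle on $\mathfrak N$ of degree zero on every ruling of $Z$ is trivial. Let $w$ be any lift to $\mathfrak N$ of the coordinate of the disc.

\begin{lemma}\label{chain}
We have
$$H^0(\mathfrak N,\OO)=R[[w,x,y]]/(xy-\tau^{l+l'}P),$$
where $P=1$ if $Z$ contains no $c_i$, and $P=w-m$ with $m\equiv w(c_i)\pmod\tau$ if $c_i\in Z$. Modulo $\tau$, the function $y$ is an equation of $E$ on the upper sheet and vanishes elsewhere, and likewise for $x$ and the lower sheet.

Near the ruling of $Q_1$ through $z$, and away from $E$, the functions $x$ and $y$ are divisible by $\tau^{l'}$ and $\tau^l$. On the ruling through a point $e\in E$ near $z$,
\begin{equation}\label{yformula}
\tau^{-l}y\equiv v\prod_{j=0}^{l-1}s(e_j)\pmod\tau ,
\end{equation}
where $v$ is a fibre coordinate with its pole at $e$ and its zero at $-e$.
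\end{lemma}
\begin{proof}
The function $w$ makes $\mathfrak N$ a family of nodal curves over $R[[w]]$. At $z_j$ it has an equation $x_jy_j=\tau P_j(w)$, where $y_j$ is the coordinate on the side of increasing $j$. We have $P_j\equiv s(e_j)\pmod\tau$ in the corresponding trivialization of $T^1$. The local equations
$$y_j\prod_{j<i<l}\tau P_i$$
define a Cartier divisor. Indeed, on the open ruling between $z_j$ and $z_{j-1}$ two consecutive ones differ by the unit $x_jy_{j-1}$. Modulo $\tau$ this unit has no zero or pole on the complete ruling, so the divisor has degree zero there. It is therefore the divisor of a function $y$, which satisfies \eqref{yformula}. Define $x$ symmetrically. Then $xy$ is a unit times $\prod_j\tau P_j$, and we rescale $x$. The presentation of the ring holds modulo $\fm$, hence holds by flatness and completeness.
\end{proof}

Now suppose that $z$ has level $h\ge1$. In this case we always take $l=h$. Let $Z^+$ be the union of $Z$ and the tangent ruling, and $\mathfrak N^+$ the completion along $Z^+$.

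\begin{lemma}\label{specialchain}
There is a morphism $(t,w):\mathfrak N^+\to\Spf R[[t]]\times\PP^1$ with the following properties. Modulo $\tau$, the functions $t$ and $w$ are a base and a fibre coordinate near the tangent ruling. The restriction of $w$ to $\mathfrak N$ is as above, and on $\mathfrak N$
$$t=H(w)+\unit\, y,$$
where $H\in R[[w]]$ has Weierstrass degree two.
\end{lemma}
\begin{proof}
Choose such coordinates on $X_0$, centred at the point of tangency. Then $E$ is given by $t=H_0(w)$, with $H_0$ of order two. Extend $w$ to the other pieces as the coordinate of the disc, and extend $t$ as $H_0(w)$. Since $H^1(\OO)$ and $H^1(w^*T_{\PP^1})$ vanish on the closed fibre of $\mathfrak N^+$, both $t$ and $w$ lift.

By Lemma \ref{chain}, $H^0(\mathfrak N,\OO)=R[[w,y]]\oplus xR[[w,x]]$. The projection of $H^0(\mathfrak N^+,\OO)$ to the second summand is surjective modulo $\tau$, since a function on the lower sheet which vanishes on $E$ extends by zero. So it is surjective. After changing $t$ by a multiple of $\tau$, we may thus assume $t\in R[[w,y]]$. The coefficient of $y$ is a unit, because $t,w$ are coordinates on the upper sheet.
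\end{proof}

By Weierstrass preparation, $t-H(w)$ is a unit of $R[[t,w]]$ times a monic quadratic $N(t,w)\in R[[t]][w]$. Thus $N(t,w)=\unit\,y$ on $\mathfrak N$.

\begin{lemma}\label{integral}
On every geometric fibre of $\mathcal X_R$ with $\tau\ne0$, the class $L$ is ample and primitive, and all members of $|L|$ are integral.
\end{lemma}
\begin{proof}
We may take $R$ to be a discrete valuation ring. A curve of degree zero, or a suitable component of a non-integral member of $|L|$, would be an integral curve $Y$ whose limit lies in a union of rulings. This limit is connected, so it lies in some $Z$ or $Z^+$.

In the second case the function $t$ is constant on $Y$. So is $w$. Otherwise $N(t,w)$ would have $2\deg w$ zeros on the normalization of $Y$, whereas near those zeros it divides $P(w)$, which has at most $\deg w$ zeros. Hence the limit does not contain the tangent ruling.

The limit is not a point, since then all functions on the completion at that point would be constant on $Y$. So it is a string of rulings with two ends, and one of the ends is not a $c_i$. There $\mathfrak X_R$ is given by $xy=\tau$, and each of $Q_1,Q_2$ is cut out set-theoretically by one function. The limit must then have a branch on each of them, a contradiction. Primitivity follows from integrality and Riemann--Roch.
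\end{proof}

\subsection{Limits of rational curves}
Assume now that $R$ is normal. We say that a rational curve $C\in|L|$ on the generic fibre is \emph{defined over $R$} if its normalization $\PP^1\to C$ is defined over $\Frac R$ and it has an equation $\rho$ over $R$ which is nonzero modulo $\fm$. For each prime $\fp\ni\tau$, the reduction of $\rho$ then gives a curve $\sigma$ and a function $d$. When no prime is mentioned we mean $\fm$. Let $\widetilde{\mathcal C}$ be the normalization of the zero scheme of $\rho$ in $\mathcal X_R$.

\begin{lemma}\label{discs}
There is a birational morphism $\varphi:\widetilde{\mathcal C}\to\PP^1_R$ which is an isomorphism over $\tau\ne0$. Over each prime containing $\tau$, it has degree one on $\sigma$ and contracts the other components.
\end{lemma}
\begin{proof}
Choose sections $s_0,s_1,s_\infty$ through three general points of $\sigma$. Let $\varphi$ be the coordinate on the generic fibre which takes the values $0,1,\infty$ on them. Over any prime of $R$ the three sections meet the same component: if the prime contains $\tau$ this is $\sigma$, and otherwise the fibre is irreducible by Lemma \ref{integral}.

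Over a prime of height one, the vertical divisor $\operatorname{div}\varphi-s_0+s_\infty$ therefore has degree zero on every component of the fibre. By Zariski's lemma it is a rational multiple of the fibre, and it is zero because $\varphi(s_1)=1$. Hence $\operatorname{div}\varphi=s_0-s_\infty$, and $\varphi$ is a morphism with the stated degrees. Over $\tau\ne0$ it is finite and birational, so it is an isomorphism.
\end{proof}

Consider the point of $\sigma$ on the ruling through $z$ and $-z$. The completed local ring of $\PP^1_R$ at this point is $R[[\xi]]$; we call it the \emph{disc at $z$}. The fibre of $\varphi$ over the point is connected, so it maps into the chain of $z$. Suppose that $z$ is not special or has positive level. We take $Z$, respectively $Z^+$, long enough to contain the image of this fibre, as well as any $c_i$ on the chain. By the theorem on formal functions, functions on $\mathfrak N$, respectively $\mathfrak N^+$, pull back to $R[[\xi]]$.

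Let $\mathcal E$ be the $\fm$-adic completion of $R((\xi))$. Since $\varphi$ is an isomorphism at the generic point of $\sigma$, we can pull \eqref{yformula} back to $\mathcal E$. Note that an element of $R[[\xi]]$ is divisible by a power of $\tau$ as soon as it is so in $\mathcal E$. Modulo a prime $\fp\ni\tau$, we may regard $\xi$ as a coordinate on the base of the rulings of $Q_1$, and hence on $E$ near $z$. On the ruling through $e$, the curve $\sigma$ has the equation $\rho(e)v+\rho(-e)=0$. We obtain
\begin{equation}\label{key}
\tau^{-l}y\equiv\Phi(e):=F(e)\,\frac{\rho(-e)}{\rho(e)}\prod_{j=0}^{l-1}s(e_j)\pmod\fp ,
\end{equation}
where $F$ is a unit. In particular
\begin{equation}\label{order}
\ord_e\Phi=-d(e)+\#\{\,0\le j<l: s(e_j)=0\,\}.
\end{equation}

We write $[\,\cdot\,]$ for the truth value, $0$ or $1$, of a statement. When $c_i$ is not special, put
$$\nu_i(r)=d(c_i+r\eta)+[r<0]\qquad(r\in\ZZ).$$

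\begin{lemma}\label{ordinary}
Suppose that $z$ is not special. Then $w$ is a coordinate on the disc at $z$. If the chain of $z$ contains no $c_i$, then $d(z)=0$. If $z=c_i+r\eta$, then $\nu_i(r)\in\{0,1\}$, and this number is the same for all primes $\fp\ni\tau$.
\end{lemma}
\begin{proof}
The first assertion can be checked modulo $\fm$, where it is clear. In $R[[\xi]]$ we have $(\tau^{-l'}x)(\tau^{-l}y)=P(w)$. Hence $\tau^{-l}y$ is a unit or, if $P\ne1$, possibly a unit times $w-m$. By \eqref{order}, its order at $z$ is $-d(z)$ in the first case. In the second case its order modulo $\fp$ at $c_i+r\eta$ is $1-\nu_i(r)$.
\end{proof}

\begin{lemma}\label{special}
Suppose that $z$ has level $h\ge1$. On the disc at $z$, the function $t$ has Weierstrass degree two, and $w=a/b$, where $a\in R[[\xi]]$ and $b$ is a Weierstrass polynomial having no root in common with $a$. Moreover
\begin{equation}\label{norm}
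b^2N(t,a/b)=\tau^hU,\qquad U\in R[[\xi]],\qquad U/b^2\equiv\Phi\pmod\fp
\end{equation}
for all $\fp\ni\tau$, after adjusting the unit $F$.

If the chain of $z$ contains no $c_i$, then $U$ is a unit and $d(z)=2\deg b$. Otherwise $U$ divides $t-H(m)$, and $w=m$ at the roots of $U$.
\end{lemma}
\begin{proof}
By Grothendieck's existence theorem $w$ lies in $\Frac R[[\xi]]$. It is regular and nonzero modulo $\fm$. Apply Weierstrass preparation to a numerator and a denominator, and cancel their monic greatest common divisor, which has coefficients in $R$ by normality. This gives $a$ and $b$. Modulo $\fm$ we have $t=H(w)$, and $w$ is a coordinate. Formula \eqref{norm} follows from \eqref{key}, since $N=\unit\,y$.

Let $\xi_0$ be a root of $U$, with values in a complete discrete valuation ring dominating $R$. Then $b(\xi_0)\ne0$, since otherwise $a(\xi_0)=0$ too. So $N(t,w)$ vanishes at $\xi_0$, which forces $w(\xi_0)$ into the maximal ideal. The corresponding point of $C$ thus specializes into $Z$, and $x,y$ are regular near it. The relation $xy=\tau^{l+l'}P$ shows that $P\ne1$ and that
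$$\ord_{\xi_0}U=\ord_{\xi_0}y\le\ord_{\xi_0}(w-m).$$
Since $t-H(m)=H(w)-H(m)+\unit\,y$, it follows that $U$ divides $t-H(m)$. If $P=1$ there are no roots, and \eqref{order} gives $d(z)=2\deg b$.
\end{proof}

For special $z$, all the choices made modulo $\tau$ can be fixed once and for all on $X_0$. We do so. Then the unit $F$ in \eqref{norm} does not depend on $s$ or $\rho$.

Suppose that no $c_i$ is special. The set $M_i=\{r:\nu_i(r)=1\}$ has finitely many elements $\ge0$, and equally many gaps $<0$. So
$$M_i=\{\lambda_{i,1}-1>\lambda_{i,2}-2>\cdots\}$$
for a partition $\lambda_i$. At a point $z$ of positive level $h(z)$, we call the nonnegative integer $d(z)/2$ the \emph{weight}.

\begin{definition}
The \emph{state} of $C$ is the collection of the partitions $\lambda_1,\dots,\lambda_{16}$ and of the weights.
\end{definition}

By Lemma \ref{ordinary} the state determines $d$, and hence the limit of $C$. Summing $\sum_e\ord_e\rho=2g$ by parts gives
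\begin{equation}\label{size}
g=\sum_i|\lambda_i|+\sum_{h(z)\ge1}h(z)\,d(z)/2 .
\end{equation}
So there are finitely many states, and $\max M_i\le g-1$. Equality holds only for the state $\Sigma_i$ in which $\lambda_i=(g)$ and everything else is zero.

\begin{lemma}\label{row}
Suppose that no $c_i$ is special. At most one rational curve defined over $R$ has state $\Sigma_i$, and such a curve is nodal.
\end{lemma}
\begin{proof}
Write $c=c_i$. The limit $C_0$ consists of the $2g-1$ rulings joining
$$\eta-c,\ \ c,\ \ -c,\ \ c+\eta,\ \ -c-\eta,\ \ \dots,\ \ c+(g-1)\eta,$$
and of the curve $\sigma$, a fibre of the second projection of $Q_1$, which joins the two ends. It is nodal, with $2g$ nodes on $E$ and $g-1$ nodes where $\sigma$ crosses the rulings of $Q_1$. So $C$ is nodal. At the points of $E$ other than $c$, the curve is a graph $w=\phi(x,y)$ in $xy=\tau$, and the node is smoothed. Hence the remaining $g$ nodes persist.

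Persistence of a node off $E$ is one equation on $|L|$, whose differential modulo $\fm$ is evaluation at the node. At $c$ the curve is a graph $w=\phi(x,y)$ in $xy=\tau w$, and its smoothing parameter has the form $\tau(\phi(0,0)+\tau\cdots)$. Dividing by $\tau$ gives an equation whose differential is evaluation at $c$.

These $g$ differentials are independent. Indeed, a section of $L$ vanishing at the $g$ points vanishes on the ruling of $Q_2$ through $c$. It vanishes on the next ruling, where it has two zeros, and so on along the chain. Thus it defines $C_0$. By Hensel's lemma the $g$ equations have a unique solution.
\end{proof}

\subsection{Multiple transitivity}
We now choose $\Lambda_0$ and $s$. Fix a point $z^*$ of level $1$, and put $\gamma_1=z^*-(g-1)\eta$. Choose $\gamma_2,\dots,\gamma_{16}\in E(k)$ very general, subject to the condition that the sixteen points form a divisor of $T^1$. Since $\eta$ and $\eta'$ are independent, so are $\eta,\gamma_2,\dots,\gamma_{16}$. For $u\in E$ put
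$$c_i(u)=\gamma_i+(-1)^iu .$$
Call $u$ a \emph{collision} if some $c_i(u)$ is special. In that case the other fifteen points and $\eta$ are independent, so $u$ is good. The generic point of $E$ is good too, and there no $c_i$ is special.

There are countably many collisions. So we can choose an affine open $B\subset E$ containing all of them, over which the $c_i$ lie on distinct rulings of $Q_2$ and are the zeros of a section $s$. Put $\Lambda_0=\OO(B)$ and $K=\Frac\Lambda$.

By a \emph{place} we mean an extension of the $\tau$-adic valuation to $\overline K$. Every rational curve in $|L|$ on $\mathcal X_{\overline K}$ has a state at every place. The group $\operatorname{Aut}(\overline K/K)$ is transitive on the places, and acting simultaneously on a curve and on a place does not change the state.

Fix finitely many rational curves and a collision $u$. Let $A$ be the completion of $\Lambda$ at the point $(u,\tau=0)$, and embed $\overline K$ in an algebraic closure of $\Frac A$. Let $R$ be the normalization of $A$ in a finite extension over which the curves and their normalizations are defined. Each height one prime $\fp\ni\tau$ of $R$ is induced by a place. By changing the embedding, we can arrange that any given place occurs.

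The curves are defined over $R$. For otherwise one of them gives a rational map from $\Spec R$ to $|L|$ which is not regular. By Zariski's main theorem its limit along some divisorial valuation centred at $\fm$ is then not defined over $k$. But by Lemma \ref{ordinary} the function $d$ of this limit is supported on the special points and on the chains of the $c_i(u)$, hence on $E(k)$.

The next proposition is the heart of the argument.

\begin{prop}\label{move}
Let $r>r'$ be integers with $2c_i(u)=-(r+r')\eta$. Put $z=c_i(u)+r\eta$, a point of level $h=r-r'$. Let $C$ be defined over $R$, and consider its states at the height one primes $\fp\ni\tau$.
\begin{enumerate}
\item The partitions $\lambda_j$, $j\ne i$, do not depend on $\fp$.
\item The sum $\nu_i(r)+\nu_i(r')$ does not depend on $\fp$.
\item If this sum is $1$, then $d(z)/2+\nu_i(r)=\deg b$, where $b$ belongs to the disc at $z$. If moreover $\deg b>0$, then $\nu_i(r)$ takes both values $0$ and $1$ as $\fp$ varies.
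\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is contained in Lemma \ref{ordinary}.

Write $N(H(m),w)=(w-m)(w-m')$, and work modulo $\fp$. The involution of $E$ near $z$ which preserves $H(w)$ is $e\mapsto h\eta-e$. It exchanges the distinct points $e=c_i+r\eta$ and $e'=-c_i-r'\eta$, and we have $c_i=e_{2r}=e'_{-2r'-1}$. These are therefore the two points $w=m$ and $w=m'$, and $w=m$ at the one for which the index of $c_i$ is less than $h$.

If $r+r'\ge0$, this point is $e'$, and $r>0$. By \eqref{order}, the orders of $\Phi$ at $e'$ and $e$ are $\nu_i(r')$ and $-\nu_i(r)$. If $r+r'<0$, it is $e$, and $r'<0$. The orders at $e$ and $e'$ are then $1-\nu_i(r)$ and $\nu_i(r')-1$. In both cases
\begin{equation}\label{Phi}
\Phi\equiv\unit\,w^{-d(z)}(w-m)^{\alpha}(w-m')^{-\alpha'},
\end{equation}
where
$$(\alpha,\alpha')=\begin{cases}(\nu_i(r'),\ \nu_i(r))&\text{if }r+r'\ge0,\\ (1-\nu_i(r),\ 1-\nu_i(r'))&\text{if }r+r'<0.\end{cases}$$
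Since $U$ divides $t-H(m)$, its reduction has at most simple zeros at $w=m,m'$, and no others. Comparing with $U/b^2\equiv\Phi$ gives
\begin{equation}\label{Ub}
U\equiv\unit(w-m)^\alpha(w-m')^{\alpha'},\qquad b\equiv\unit\,w^{d(z)/2}(w-m')^{\alpha'}.
\end{equation}
Thus $\alpha+\alpha'$ is the Weierstrass degree of $U$, which proves (2).

Suppose that $\alpha+\alpha'=1$. Then $\alpha'=\nu_i(r)$, and \eqref{Ub} gives the formula for $\deg b$. The series $U$ has a single root $\xi_0\in\fm$, and $b(\xi_0)\in\fp$ if and only if $\nu_i(r)=1$. Differentiate the first equation of \eqref{norm} at $\xi_0$, where $w=m$ and $t=H(m)$. With a dot denoting $d/d\xi$, we get the following identity in $R$:
$$\unit\,\tau^h=b(\xi_0)\cdot\Big[(m-m')(\dot a-m\dot b)(\xi_0)+b(\xi_0)\,\dot t(\xi_0)\,\partial_tN(H(m),m)\Big].$$
If $\deg b>0$, both factors lie in $\fm$. So each lies in a prime of height one, and such a prime contains $\tau$.

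No such prime $\fp$ contains both factors. For if $b(\xi_0)\in\fp$, then modulo $\fp$ the point $\xi_0$ is the point $w=m'$ and is a simple zero of $b$. Since $a-mb\equiv(w-m)b$, the second factor reduces to $-(m-m')^2\dot b(\xi_0)\ne0$. Hence $\nu_i(r)=1$ at a prime containing the first factor, and $\nu_i(r)=0$ at a prime containing the second.
\end{proof}

\begin{prop}\label{transitive}
The generic fibre of $\mathcal X$ is a point of $\mathcal U_k$, and $\Gamma_g$ is $16$-transitive.
\end{prop}
\begin{proof}
We claim that for distinct rational curves $C_1,\dots,C_n$ over $\overline K$, with $n\le16$, there is a place at which $C_i$ has state $\Sigma_i$ for every $i$. Granting this, all rational curves are nodal by Lemma \ref{row}, so the generic fibre lies in $\mathcal U_k$ by Lemmas \ref{family} and \ref{integral}. Since all places are conjugate, the uniqueness in Lemma \ref{row} shows that any two $16$-tuples of distinct curves are conjugate.

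We prove the claim by induction on $n$. Among the places at which $C_i$ has state $\Sigma_i$ for all $i<n$, call \emph{extremal} those at which $\max M_n$, for the curve $C_n$, is as large as possible. We show that $C_n$ has state $\Sigma_n$ at an extremal place. We use repeatedly that, by Proposition \ref{move}(1) and \eqref{size}, a collision of $c_j$ preserves the state $\Sigma_i$ for $i\ne j$. Unless we say otherwise, all data refer to $C_n$.

\emph{At an extremal place all weights vanish.} Suppose that $d(z)>0$ at a point of level $h\ge1$. Put $r'=\max M_n$ and $r=r'+h$, and choose $u$ with $c_n(u)+r\eta=z$. Proposition \ref{move}(3) gives a place with $r\in M_n$, contradicting extremality.

\emph{At an extremal place $\lambda_j$ is empty for $j\ne n$.} Otherwise put $r=\max M_j\ge0$ and $r'=\min(\ZZ\setminus M_j)\le-1$, and choose $u$ with $2c_j(u)=-(r+r')\eta$. Proposition \ref{move} gives a place with a positive weight and the same $\lambda_n$. If $j<n$, we must check that $C_j$ keeps its state. As $C_n\ne C_j$, the state of $C_n$ was not $\Sigma_j$. Hence $r\le g-2$ and $r+r'-(g-1)\le-2$. So both $g-1$ and $r+r'-(g-1)$ belong to the set $M_j$ of $C_j$, and by Proposition \ref{move}(2) they still do at the new place. Thus the new place is extremal, contradicting the first step.

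\emph{At an extremal place $\lambda_n$ has one row.} Otherwise let $r_0>r$ be the two largest elements of $M_n$, and put $r'=\min(\ZZ\setminus M_n)<r$. Choose $u$ with $2c_n(u)=-(r+r')\eta$. Again we get a place with a positive weight. Since $r+r'-r_0<r'$, both $r_0$ and $r+r'-r_0$ lie in $M_n$, and they remain there. So the new place is extremal, and this is again a contradiction.
\end{proof}

\section{The case $p\ne2$}

\subsection{Preliminary lemmas}
We use the collision $u=0$, at which $c_1+(g-1)\eta=z^*$. The pairs occurring in Proposition \ref{move} are those with $r+r'=2g-3$. Write $A=k[[u,\tau]]$. By Lemma \ref{cover}, we can take $R$ to be Galois over $A$ and such that all the rational curves and their branches are defined over $\Frac R$. Let $\mathcal K$ be the set of curves which have state $\Sigma_1$ at some height one prime over $\tau$. By Lemma \ref{row}, its members are all conjugate under the Galois group.

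\begin{lemma}\label{cubic}
The set $\mathcal K$ has three elements. There is a height one prime $\fq\not\ni\tau$ of $R$ whose inertia group contains an element acting on $\mathcal K$ as a transposition.
\end{lemma}
\begin{proof}
Let $C_0$ be the specialization at $u=0$ of the limit curve with state $\Sigma_1$. Its last ruling is tangent to $E$ at $z^*$. The preceding ruling meets $\sigma$ at $z^*$, and these two curves are transverse to each other and to $E$. The node at $c_1$ and the other $g-2$ nodes off $E$ are as before.

As in Lemma \ref{row}, the persistence of these $g-1$ nodes imposes $g-1$ equations on $|L|$. Their differentials, together with evaluation at $z^*$, are independent. So they cut out a formal family $\Spf A[[\zeta]]$, whose members are given near $z^*$ by
$$\zeta=G(w,x,y),\qquad xy=\tau ,$$
where $Q_1=\{y=0\}$. The tangency on $Q_2$ shows that $G$ has a unit as coefficient of $y$ and of $w^2$. On $Q_1$ it has a nondegenerate critical point. Since $p\ne2$, we can change $w$ so that
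$$G=w^2+G_1(x)+G_2(y),$$
where $G_2'$ is a unit and $G_1'$ has Weierstrass degree one.

The singular points of the members near $z^*$ are given by $w=0$ and $xG_1'(x)=yG_2'(y)$. Eliminating $y$ gives $\tau=\unit\,x^2G_1'(x)$. By Weierstrass preparation this is a cubic equation
$$x^3+a_1x^2+\tau a_2x+\tau a_3=0,\qquad a_i\in A,\quad a_3\in A^\times .$$
Modulo $\tau$, the limit curve with state $\Sigma_1$ belongs to our family. So the root $-a_1$ is the $x$-coordinate of the point where $\sigma$ crosses the last ruling of $Q_1$. These two curves meet $E$ at $z^*-u$ and $z^*+u$. Hence $a_1\equiv\unit\,u\pmod\tau$.

The cubic is irreducible, since it is a Weierstrass polynomial whose constant term is not in the square of the maximal ideal of $A$. Each root gives an integral curve with $g$ singular points, that is, a rational curve. Distinct roots give distinct curves, since a rational curve has no further singular points. The root which reduces to $-a_1$ at a given prime over $\tau$ has state $\Sigma_1$ there. So these three curves form $\mathcal K$.

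The discriminant of the cubic is $\tau D$, with $D\equiv-4a_1^3a_3\equiv\unit\,u^3\pmod\tau$. Hence some prime factor of $D$ has odd multiplicity. At a prime $\fq$ above it, the inertia group moves the square root of the discriminant.
\end{proof}

We must show that the other curves are not affected along $\fq$. When $p$ is small this needs the following computation. Along each tangent ruling, choose the coordinates on $X_0$ so that $E$ is $t=w^2$. A state determines a divisor on $E$, and hence a section $\rho$, for every position of the points $c_i$.

\begin{lemma}\label{generic}
Fix a state and a point $z$ of positive level $h$. For $c_1=\gamma_1$ and general $c_2,\dots,c_{16}$, the coefficient of $w\,dw$ in the expansion of $d\log\Phi$ at $z$ is nonzero.
\end{lemma}
\begin{proof}
Since $F$ is fixed, the coefficient is a rational function of $c_2,\dots,c_{16}$. We show that it has a pole. Put $r'=\max M_2$ and $r=r'+h$, and let $c_2+r\eta$ tend to $z$, the points $c_3,\dots,c_{16}$ remaining general. The computation of \eqref{Phi} shows that $\Phi$ is a unit times a fixed power of $w$ times $(w-m)^\alpha(w+m)^{-\alpha'}$. Here $m$ tends to $0$, and $\alpha-\alpha'=\nu_2(r')-\nu_2(r)=1$. So the coefficient is $-m^{-2}$ plus a regular function.
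\end{proof}

As the $\gamma_i$ are very general, the conclusion holds at $u=0$ for all states and all $z$.

\begin{lemma}\label{immersed}
Let $C\notin\mathcal K$, and let $\fq\not\ni\tau$ be a prime of $R$. Then the map $\PP^1\to\mathcal X$ given by Lemma \ref{discs} is an immersion over $\fq$.
\end{lemma}
\begin{proof}
We check this on each disc. If $z$ is not special, $w$ is a coordinate on the disc. If $z$ has level zero, the ruling of $Q_1$ through $z$ is the tangent ruling of the chain of $z+\eta$, and $t$ is a coordinate. If $z$ has level $h\ge1$ and $b=1$, then $w$ is again a coordinate.

There remains the case $h\ge1$ and $j=\deg b\ge1$. Then $U$ is a unit. This follows from Lemma \ref{special} unless $z=c_1+r\eta$ with $r>r'=2g-3-r$. In that case $r\ge g-1$, so $\nu_1(r)=0$ at every height one prime over $\tau$, because $C\notin\mathcal K$. Proposition \ref{move}(3) then forces $\nu_1(r')=0$, and $U$ is a unit by \eqref{Ub}.

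Completing the square changes $t$ and $w$ only by multiples of $\tau$, so we may assume $N=w^2-t$. Choose $\xi$ so that $t=\xi^2-\theta$, with $\theta\in\fm$, and $w\equiv\xi\pmod\fm$. Rescale $a$, $b$ and $U$ so that $b$ is a Weierstrass polynomial in this coordinate. Thus
$$a^2-tb^2=\tau^hU .$$
We have $\theta\notin\fq$. Otherwise the series $a+\xi b$, of Weierstrass degree $j+1$, would divide $\tau^hU$ modulo $\fq$.

In $\mathcal E$ put $\sqrt t=\xi(1-\theta/\xi^2)^{1/2}$. A direct computation gives
$$d\log\frac{(a+b\sqrt t)^2}{U}=\psi\,\frac{d\xi}{\sqrt t},\qquad\text{where}\quad\tau^hU\psi=2t(a\dot b-\dot ab)+\dot t\,ab .$$
The first equation shows that $\psi\in\mathcal E$, and the second then shows that $\psi=\sum_{n\ge0}\psi_n\xi^n\in R[[\xi]]$. The function under the logarithm is a unit of $\mathcal E$ of order $2j+2$ modulo $\fm$. Taking residues gives
$$2j+2=\psi_0+\tfrac12\psi_2\theta+\theta^2(\cdots).$$
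Modulo $\fm$ the left side of the first equation is $d\log(w^2/\Phi)$, so $\psi_2$ is a unit by Lemma \ref{generic}. Hence $\psi_0$ is a unit if $2j+2\ne0$ in $k$, and a unit times $\theta$ otherwise. In both cases $\psi_0\notin\fq$.

At a point over $\fq$ where the map is not immersive, we would have $\dot t=2\xi=0$ and $a\dot b-\dot ab=0$. This would give $\psi_0\in\fq$.
\end{proof}

\subsection{Proof of the main result}

\begin{prop}
If $p\ne2$, then $\Gamma_g=S_{n_g}$.
\end{prop}
\begin{proof}
Let $\iota$ be the element of the inertia group at $\fq$ given by Lemma \ref{cubic}, and let $C\notin\mathcal K$. The curves $C$ and $\iota C$ have the same reduction at $\fq$. By Lemma \ref{immersed} this reduction is immersed, with normal bundle $\OO(-2)$. The space of stable maps is therefore unramified over the base at this point, and $\iota C=C$. So $\iota$ is a simple transposition. As $\Gamma_g$ is $2$-transitive by Proposition \ref{transitive}, it contains all transpositions.
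\end{proof}

\section{The case $p=2$}

\subsection{Preliminary lemmas}
Let $\chi$ and $\beta$ be the sign characters of the two covers in Lemma \ref{cover}, and let $\delta$ be the determinant of $H^2(S,\QQ_3(1))$. These are characters with values $\pm1$, defined on $\mathcal U$ away from the prime $3$.

We first work over $\CC$. For $(S,L)\in\mathcal U_\CC$ let $\mathcal J\to|L|$ be the family of compactified Jacobians, parametrizing torsion-free sheaves of rank one and Euler characteristic $1$. It is the smooth projective fine moduli space of stable sheaves on $S$ with Mukai vector $(0,L,1)$.

\begin{lemma}\label{localization}
On $\mathcal U_\CC$, the determinant of the monodromy on $H^*(\mathcal J,\QQ)$ is $\chi\beta$.
\end{lemma}
\begin{proof}
It suffices to treat a family over a smooth variety $T$, which we may shrink. After pulling back to the total space and shrinking, we may assume that the relative linear system is $\PP^g\times T$. Call a constructible complex of $\QQ$-sheaves \emph{negligible} if, on the strata of some stratification, the alternating sum of its cohomology sheaves has rank zero and trivial determinant. This property is preserved by tensoring with any constructible complex, and by finite \'etale direct images.

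It is also preserved by direct image with compact support along $\mathbb A^1\times Y\to Y$. To see this, stratify $Y$, so that we have to treat a finite \'etale subscheme of $\mathbb A^1\times Y$ and its complement. For the complement, duality reduces us to the cohomology of a free group of some rank $n$. With coefficients in a representation $V$, it is computed by $V\to Z^1(V)$, and a basis of the group identifies the space of cocycles $Z^1(V)$ with $V^n$. Two bases differ by Nielsen transformations, which change this identification by elementary or monomial matrices over the group ring. So a loop in $Y$ acts on the determinant of cohomology by $(\pm1)^{\dim V}\det(\gamma\mid V)$, where the sign and the loop $\gamma$ in the total space do not depend on $V$. This equals $1$ for a virtual local system of rank zero and trivial determinant.

Next, the direct image of $\QQ$ under $\mathcal J\to\PP^g\times T$ is negligible on the locus of curves which are not rational. Stratify this locus so that the curves $C$ have a simultaneous normalization $\widetilde C$. Pulling sheaves back to $\widetilde C$ and dividing by torsion, we partition the compactified Jacobian into $\Pic^0C$-invariant pieces, each mapping equivariantly onto a component $\Pic^n\widetilde C$. The kernel of $\Pic^0C\to\Pic^0\widetilde C$ is connected, so the compactly supported cohomology of the fibres is constant along $\Pic^n\widetilde C$. The class of each piece is therefore a multiple of $\sum_i(-1)^i\bigwedge^iH^1(\widetilde C)$. This is negligible, because $H^1(\widetilde C)$ is nonzero and symplectic.

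Decomposing $\PP^g$ into affine spaces, we conclude that only the rational curves contribute to the determinant. For such a curve, the compactified Jacobian is the disjoint union of torsors under the tori $\mathbb G_m^I$, where $I$ runs over the sets of nodes. The pieces with $I=\emptyset$ contribute $\chi$. For $|I|=1$, the total cohomology is the permutation representation on the two branches of the node, so these pieces contribute $\beta$. The pieces with $|I|\ge2$ are negligible, since the determinant of their cohomology is an even power of the character $\det H_1$.
\end{proof}

We use two theorems of Markman on smooth projective fine moduli spaces $M(v)$ of stable sheaves on $S$, of dimension at least $4$. Let $e_v\in H^*(S)\otimes H^*(M(v))$ be the Mukai vector of a universal sheaf, normalized so that it does not depend on the choice of that sheaf.
\begin{itemize}
\item The K\"unneth components of $e_v$ generate the ring $H^*(M(v),\QQ)$ \cite{Ma1}.
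\item For every isometry $\phi$ of the Mukai lattice with $\phi(v)=v'$, there is a ring isomorphism $\phi':H^*(M(v),\QQ)\to H^*(M(v'),\QQ)$ with $(\phi\otimes\phi')(e_v)=e_{v'}$ \cite{Ma2}.
\end{itemize}

\begin{lemma}\label{product}
We have $\chi\beta=\delta^{\epsilon_g}$ on $\mathcal U_\CC$, and also on $\mathcal U_k$ when $p=2$.
\end{lemma}
\begin{proof}
By the first theorem, $H^*(\mathcal J)$ is the quotient of a symmetric algebra on copies of $H^*(S)$ by an ideal, compatibly with monodromy. By the second, this ideal is invariant under the integral isometries of $H^2(S)$ which fix $L$. It is therefore invariant under their Zariski closure $O(L^\perp\otimes\CC)$. The determinant on $H^*(\mathcal J)$ is an algebraic character of this group, hence a power of $\delta$.

To find the exponent, take the reflection in a root of an $E_8$ summand of $H^2(S,\ZZ)$ orthogonal to $L$. There is an isometry of the Mukai lattice which fixes this summand and sends $(0,L,1)$ to $(1,0,1-g)$. So we may compute on the Hilbert scheme $S^{[g]}$ instead, where the reflection acts as a monodromy operator coming from $S$. By \cite{GS}, the sum $\bigoplus_gH^*(S^{[g]})q^g$ is, equivariantly, the symmetric algebra on $\bigoplus_{n\ge1}H^*(S)q^n$. The traces of the reflection thus have the generating series
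$$\prod_{n\ge1}(1-q^n)^{-23}(1+q^n)^{-1}=\prod_{n\ge1}(1-q^n)^{-24}\cdot\sum_{j\in\ZZ}(-1)^jq^{j^2},$$
by Gauss's identity. Hence its $(-1)$-eigenspace on $H^*(S^{[g]})$ has dimension $\epsilon_g$. With Lemma \ref{localization}, this proves the formula over $\CC$.

The \'etale double cover defined by $\chi\beta\delta^{\epsilon_g}$ is therefore trivial over some number field. Let $\OO$ be the local ring of this field at a prime above $2$. As $\mathcal U_\OO$ is smooth over $\OO$, it is normal. So the cover is trivial on $\mathcal U_\OO$, and hence on $\mathcal U_k$.
\end{proof}

\begin{lemma}\label{beta}
If $p=2$, then $\beta$ is trivial on $\mathcal U_k$.
\end{lemma}
\begin{proof}
Let $(S,L)$ be a point of $\mathcal U_k$ over a field $K\supseteq k$, which we may assume perfect. We identify quadratic characters with elements of $K/\wp K$, where $\wp(f)=f^2+f$.

Near a rational curve, the members of $|L|$ of geometric genus one form the $g$ coordinate axes for the smoothing parameters of the nodes. Let $V$ be the normalization of the union of the curves in $|L|$ which contain these axes. It is a smooth projective curve over $K$, possibly disconnected. Over each of its generic points, take the Jacobian of the normalization of the corresponding nodal curve.

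The points of $V$ lying over rational curves correspond to pairs consisting of a rational curve and one of its nodes. At such a point the Jacobian has reduction of type $I_1$, split exactly over the field of definition of the two branches. At all other points it has good reduction. Indeed, there the stable limit of the map is the normalization of a curve of geometric genus one in $S$. Inertia acts trivially on this limit, because the map is birational, and the criterion of N\'eron--Ogg--Shafarevich applies.

For a Weierstrass equation $y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6$ in characteristic $2$ we have, with the usual polynomial $b_8$ in the $a_i$,
$$\Delta=a_1^4b_8+a_1^3a_3^3+a_3^4,\qquad j=a_1^{12}/\Delta .$$
Since $j$ has a pole on every component of $V$, we have $a_1\ne0$. Put $f=(a_1a_2+a_3)/a_1^3$. A change of Weierstrass equation changes $f$ by an element of the image of $\wp$. If the equation is minimal at a point $P$ of type $I_1$, the branches of the node generate the Artin--Schreier extension with class $f(P)$. The sign on all the branches is the sum of the corestrictions of these classes, so
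$$\beta=\sum_{P\text{ of type }I_1}\Tr_{K(P)/K}f(P)\quad\text{in }K/\wp K .$$

Apply the residue theorem to $f\,d\log j=f\,d\log\Delta$. Since $\Res(\phi^2\,d\log j)=\Res(\phi\,d\log j)^2$ for every function $\phi$, each residue can be computed, modulo $\wp$, from a local minimal equation. At a point of type $I_1$ it is $f(P)$. At a point of good reduction we use
$$f\,\frac{d\Delta}{\Delta}=\frac{a_1a_2+a_3}{\Delta}\Big(a_1\,db_8+a_3^2\,da_3+a_3^3\,\frac{da_1}{a_1}\Big).$$
As $\Delta=a_3^4$ wherever $a_1=0$, the residue is $\ord_Pa_1\in\mathbb F_2$. Hence $\beta$ is represented by an element of $\mathbb F_2\subset\wp k$.
\end{proof}

\begin{lemma}\label{delta}
If $p=2$, then $\delta$ is nontrivial on $\mathcal U_k$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{family} with $\Lambda_0$ the function field of $H^0(T^1)$ and $s$ the generic section. Its zeros are permuted by the full group $S_{16}$, since the ordered $16$-tuples with a given sum form the irreducible variety $E^{15}$. The point is good. So by Lemmas \ref{family} and \ref{integral}, the generic fibre $S$ lies in the smooth locus of $\mathfrak B_g$.

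The model $\mathcal X$ is strictly semistable. The weight spectral sequence \cite{RZ} gives an equality of virtual Galois representations
$$[H^*(S)]=[H^*(Q_1)]+[H^*(\widetilde Q_2)]-[H^*(E)]-[H^*(E)(-1)].$$
The Galois group acts on the right side only by permuting the sixteen exceptional classes. So $\delta$ is the sign of this permutation, and is nontrivial. It is therefore nontrivial on the smooth locus of $\mathfrak B_g$, and on its dense open subset $\mathcal U_k$.
\end{proof}

\subsection{Proof of the main result}

\begin{prop}
If $p=2$, then $\Gamma_g=A_{n_g}$ when $\epsilon_g$ is even, and $\Gamma_g=S_{n_g}$ when $\epsilon_g$ is odd.
\end{prop}
\begin{proof}
By the classification of finite simple groups, a finite $6$-transitive permutation group contains the alternating group \cite{Ca}. So $\Gamma_g\supseteq A_{n_g}$ by Proposition \ref{transitive}. By Lemmas \ref{product} and \ref{beta}, the sign character is $\chi=\delta^{\epsilon_g}$. By Lemma \ref{delta}, it is trivial if and only if $\epsilon_g$ is even.
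\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{Be} A. Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. 97 (1999), 99--108.

\bibitem{BLC} A. Bruno and M. Lelli-Chiesa, \emph{Irreducibility of Severi varieties on K3 surfaces}, arXiv:2112.09398.

\bibitem{BL} J. Bryan and N. C. Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. 13 (2000), 371--410.

\bibitem{Ca} P. J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. 13 (1981), 1--22.

\bibitem{Ch1} X. Chen, \emph{Rational curves on K3 surfaces}, J. Algebraic Geom. 8 (1999), 245--278.

\bibitem{Ch2} X. Chen, \emph{Singularities of rational curves on K3 surfaces}, arXiv:math/9812050.

\bibitem{Ch3} X. Chen, \emph{A simple proof that rational curves on K3 are nodal}, Math. Ann. 324 (2002), 71--104.

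\bibitem{CD1} C. Ciliberto and T. Dedieu, \emph{On universal Severi varieties of low genus K3 surfaces}, Math. Z. 271 (2012), 953--960.

\bibitem{CD2} C. Ciliberto and T. Dedieu, \emph{Limits of pluri-tangent planes to quartic surfaces}, in: Algebraic and Complex Geometry, Springer Proc. Math. Stat. 71 (2014), 123--199.

\bibitem{CLM} C. Ciliberto, A. Lopez and R. Miranda, \emph{Projective degenerations of K3 surfaces, Gaussian maps, and Fano threefolds}, Invent. Math. 114 (1993), 641--667.

\bibitem{Fr} R. Friedman, \emph{Global smoothings of varieties with normal crossings}, Ann. of Math. 118 (1983), 75--114.

\bibitem{GS} L. G\"ottsche and W. Soergel, \emph{Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces}, Math. Ann. 296 (1993), 235--245.

\bibitem{Ha} J. Harris, \emph{Galois groups of enumerative problems}, Duke Math. J. 46 (1979), 685--724.

\bibitem{Mad} K. Madapusi, \emph{Connected components of special cycles on Shimura varieties}, arXiv:2505.02084.

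\bibitem{Ma1} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002), 61--82.

\bibitem{Ma2} E. Markman, \emph{On the monodromy of moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 17 (2008), 29--99.

\bibitem{PP} J. Pajwani and A. P\'al, \emph{An arithmetic Yau--Zaslow formula}, preprint, 2022.

\bibitem{RZ} M. Rapoport and T. Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982), 21--101.

\bibitem{Sa} R. Saini, \emph{Rational curves on K3 surfaces of small genus}, arXiv:2011.10181.

\bibitem{YZ} S.-T. Yau and E. Zaslow, \emph{BPS states, string duality, and nodal curves on K3}, Nuclear Phys. B 471 (1996), 503--512.

\bibitem{Zh} S. Zhan, \emph{Monodromy of rational curves on K3 surfaces of low genus}, J. Pure Appl. Algebra 226 (2022), 107021.

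\end{thebibliography}

\end{document}
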